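\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\d{\partial}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\Re{{\sf Re}\,}
\def\Im{{\sf Im}\,}
\def\tr{{\rm tr}}
\def\dist{{\rm dist}}

\begin{document}

\title[Global obstructions to embeddability]{Global obstructions to embeddability into hyperquadrics and transcendence of Calabi--Yau metrics}
\author{Claude}
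\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Ricci-flat K\"ahler metric on a compact manifold is either flat or transcendental: in no chart are its coefficients algebraic over the field generated by the holomorphic and antiholomorphic functions. In the non-flat case, the unit tangent bundle and the strongly pseudoconvex hypersurfaces defined by the potentials are nowhere transversally holomorphically embeddable into hyperquadrics of any dimension. The proof combines Hodge theory with a continuation theorem that makes embeddability at one point a global condition. The latter also characterizes the embeddable sphere bundles over simply connected projective manifolds and answers, for hypersurfaces, a question of Forstneri\v c.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hyperquadrics are the flat models for Levi-nondegenerate real hypersurfaces, but they are far from being universal targets for holomorphic embeddings. Real-algebraic hypersurfaces can be transversally embedded into them by a theorem of Webster \cite{We}, whereas most real-analytic ones cannot, by the work of Forstneri\v c \cite{Fo86,Fo04} and Faran \cite{Fa}. Zaitsev \cite{Za} showed that embeddability forces polynomial identities among the derivatives of a defining function along a Segre variety. This allowed him to write down the first nonembeddable examples, given by lacunary power series. Further local obstructions were found by Kossovskiy--Xiao \cite{KX} and, for the related problem of equivalence to an algebraic hypersurface, by Huang--Ji--Yau \cite{HJY} and Gregorovi\v c--Kossovskiy \cite{GK}.

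To apply any of these tests one has to know the Taylor expansion of the hypersurface. They are therefore of little help for the real-analytic objects that geometry supplies through existence theorems. The best known such objects are the Ricci-flat K\"ahler metrics of Yau \cite{Ya}. It is commonly expected that these have no closed form on compact manifolds, and in practice they are approximated by algebraic metrics (see Donaldson \cite{Do}). To our knowledge, however, it has not been proved that they are not algebraic themselves, even for K3 surfaces. The main purpose of this paper is to settle both embeddability and algebraicity for all of them.

\begin{Thm}\label{cy}
Let $(X,g)$ be a compact Ricci-flat K\"ahler manifold that is not flat. Then no nonempty open subset of either of the following real-analytic hypersurfaces is transversally holomorphically embeddable into a hyperquadric of any dimension:
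\begin{enumerate}
\item[(a)] the unit tangent bundle $\{v\in TX: g(v,\bar v)=1\}$;
\item[(b)] the strongly pseudoconvex hypersurface $\Im w=\phi(z,\bar z)$, where $\phi$ is any local K\"ahler potential of $g$.
\end{enumerate}
\end{Thm}

Here $TX$ is the holomorphic tangent bundle. In terms of the metric alone we obtain:

\begin{Thm}\label{transc}
Let $(X,g)$ be a compact Ricci-flat K\"ahler manifold that is not flat, and let $U\subset X$ be any connected holomorphic chart. Then at least one coefficient $g_{i\bar j}$ is transcendental over the field generated by all holomorphic functions on $U$ and their conjugates.

In particular, $g$ is not real-algebraic in any local holomorphic coordinates. More generally, it is nowhere the pullback of a Hermitian form with real-algebraic coefficients, of any signature, under a local holomorphic map into a space of any dimension.
\end{Thm}

The theorems apply to every K\"ahler class on every K3 surface, and on every simply connected compact Calabi--Yau or hyperk\"ahler manifold, projective or not. The closest earlier results that we know of concern holomorphic isometric immersions into complex space forms, in the tradition of Calabi \cite{Ca}. Umehara \cite{Um} proved that K\"ahler--Einstein submanifolds of $\C^N$ and of the ball are totally geodesic, and Hulin \cite{Hu} proved that compact K\"ahler--Einstein submanifolds of $\P^N$ have positive scalar curvature.

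Although the conclusions of Theorems~\ref{cy} and \ref{transc} are local, they cannot follow from the Einstein equation by a local computation. Indeed, the coefficients of the complete Ricci-flat metric of Eguchi--Hanson \cite{EH} are rational in $z$, $\bar z$ and $\sqrt{1+|z|^4}$. We thus need a way to carry embeddability from one point to the whole hypersurface. Forstneri\v c \cite[Problem 2.5]{Fo04} asked whether embeddability into algebraic models propagates in this way. For maps into spheres, continuation theorems go back to Pinchuk \cite{Pi} and have been obtained in arbitrary codimension by Mir--Zaitsev \cite{MZ}. Maps into indefinite hyperquadrics may contain arbitrary functions and need not continue at all. Nevertheless we have:

\begin{Thm}\label{propag}
Let $M$ be a connected real-analytic hypersurface, of finite type at every point, in a complex manifold. If the germ of $M$ at one point is transversally holomorphically embeddable into a hyperquadric, then so is its germ at every point of a dense open subset.
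\end{Thm}

The exceptional set can be nonempty even when $M$ is strongly pseudoconvex (Example~\ref{exceptional}). For sphere bundles over compact manifolds, the same method leads to a converse of Webster's theorem:

\begin{Thm}\label{bundles}
Let $X$ be a simply connected projective manifold and $(E,h)$ a holomorphic vector bundle over $X$ with a real-analytic Hermitian metric. Suppose that $E$ has rank at least $2$, or that it is a line bundle with negative curvature. Then the unit sphere bundle of $(E,h)$ is transversally holomorphically embeddable into a hyperquadric near some point if and only if $h$ is real-algebraic.
\end{Thm}

For $E=\cO_{\P^n}(-1)$ this covers all bounded complete circular domains with real-analytic strongly pseudoconvex boundary transversal to the radial direction. For instance, the compact strongly convex hypersurface
$$e^{|z_1|^2}+|z_2|^2=2$$
in $\C^2$ is not embeddable at any point. We also show that the example of Huang--Ji--Yau is nowhere embeddable (Example~\ref{hjy}), which was left open in \cite{Za}.

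Theorem~\ref{bundles} and its version for non-projective $X$ reduce Theorem~\ref{cy} to the case where the complexified metric lives on a finite branched cover of $X\times\overline X$. The Monge--Amp\`ere equation then writes the holomorphic volume form as a product of closed meromorphic $1$-forms on each member of a family of branched covers of $\overline X$. By Hodge theory, the factors can be replaced with holomorphic forms that are parallel for a unitary flat connection. Their values on the diagonal are bounded multivalued frames of the conjugate cotangent bundle. This forces the second Chern class to vanish against the K\"ahler class, so that the metric is flat.

In \S\ref{prelim} we fix the terminology, state the intermediate results and deduce Theorems~\ref{cy}, \ref{transc} and \ref{bundles} from them. The continuation theorem and Theorem~\ref{propag} are proved in \S\ref{continuation}, and \S\ref{applications} treats sphere bundles. \S\ref{ricci} contains the Hodge-theoretic argument. In Appendix~\ref{elementary} we use a lemma from \S\ref{ricci} to show that, on a projective manifold, a Ricci-flat potential is not an elementary function either.

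\section{Preliminaries and further results}\label{prelim}

Manifolds are connected and of positive dimension unless stated otherwise. A \emph{hyperquadric} is a hypersurface $\Im w=H(z,\bar z)$, where $H$ is a Hermitian form. A holomorphic embedding of a neighborhood of a real hypersurface $M$, sending $M$ into the hyperquadric, is \emph{transversal} if $\Im w-H(z,\bar z)$ pulls back to a defining function of $M$. We say that $M$ is \emph{embeddable at $p$} if a neighborhood of $p$ in $M$ has such an embedding into a hyperquadric of some dimension.

By a \emph{correspondence} we mean a connected, locally closed, smooth complex hypersurface $\cM\subset\cX\times\cY$ in a product of complex manifolds, such that both projections $\cM\to\cX$ and $\cM\to\cY$ are submersions. It is of \emph{finite type} if the vector fields tangent to the fibers of the two projections, together with their iterated brackets, span $T\cM$ at every point. The basic example is the complexification $\{\rho(Z,\zeta)=0\}\subset\cX\times\overline\cX$ of a real-analytic hypersurface $M=\{\rho(Z,\bar Z)=0\}\subset\cX$. Its fibers are the Segre varieties and their conjugates. It is of finite type near $M$ when $M$ is of finite type in the usual sense \cite{BER99}, for instance when the Levi form of $M$ is nowhere zero.

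\begin{Def}
A \emph{relation} at $x\in\cM$ is an identity
\begin{equation}\label{relation}
P(Z,\zeta):=\sum_{j=0}^r f_j(Z)\,k_j(\zeta)=0,\qquad (Z,\zeta)\in\cM\text{ near }x,
\end{equation}
where $f_j$ and $k_j$ are meromorphic germs on $\cX$ and $\cY$ respectively and $P\not\equiv0$ on $\cX\times\cY$. It is a \emph{shortest relation} if $f_0=k_0=1$ and $r$ is minimal among all relations at all points of $\cM$. A relation of a real hypersurface at $p$ is a relation of its complexification at $(p,\bar p)$.
\end{Def}

Clearing denominators, one can make the functions in any relation holomorphic.

\begin{Lem}\label{dictionary}
A real-analytic hypersurface $M$ is embeddable at $p$ if and only if it has a relation at $p$ with $f_j,k_j$ holomorphic and $dP(p,\bar p)\ne0$.
\end{Lem}

\begin{proof}
The pullback of the equation of a hyperquadric is such a relation. Conversely, write $P=A\rho$ and multiply by a constant to get $A(p,\bar p)=1$. Then $\Re P(Z,\bar Z)$ is a defining function of $M$ near $p$. Put $k_j^*(Z):=\overline{k_j(\bar Z)}$. The map $Z\mapsto(a,b,c,e,w)=(f(Z),k^*(Z),Z,0,0)$ is a transversal embedding into the hyperquadric $\Im w=\Re(a\cdot\bar b+c\cdot\bar e)$.
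\end{proof}

A transversal map into a hypersurface with a polynomial defining function also gives such a relation. Hence allowing these more general targets does not change the notion of embeddability.

\begin{Thm}\label{continue}
Let $\cM$ be a correspondence of finite type. Then the functions $f_j,k_j$ of a shortest relation, regarded as germs on $\cM$, continue meromorphically along every path in $\cM$. Their continuations again form shortest relations.
\end{Thm}

\begin{Cor}\label{dense}
If a real-analytic hypersurface of finite type has a relation at one point, then it is embeddable at every point of a dense open subset.
\end{Cor}

Theorem~\ref{propag} follows from Lemma~\ref{dictionary} and Corollary~\ref{dense}.

Now let $X$ be a compact complex manifold of dimension $n$, and let $Y:=\overline X$. We write points of $X\times Y$ as $(z,\chi)$ and set
$$N_\eps:=\{(z,\chi):\dist(z,\bar\chi)<\eps\}$$
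for some Riemannian metric on $X$. A real-analytic Hermitian metric $h$ on a holomorphic vector bundle $E\to X$ extends from the diagonal $\chi=\bar z$ to a holomorphic section of $E^*\boxtimes\overline E{}^*$ over $N_\eps$, for small $\eps$. We denote this section again by $h$.

\begin{Def}\label{algebraic}
The metric $h$ is \emph{algebraic} if the graph of this section lies in a $2n$-dimensional analytic subset of the compact manifold $\P\big((E^*\boxtimes\overline E{}^*)\oplus\cO\big)$.
\end{Def}

Here $\P$ denotes the bundle of lines. If $X$ is projective, Chow's theorem shows that $h$ is algebraic exactly when its coefficients in a rational frame are algebraic over $\C(X\times Y)$. This is the meaning of ``real-algebraic'' in Theorem~\ref{bundles}.

\begin{Thm}\label{chow}
Let $X$ be a simply connected compact complex manifold and $(E,h)$ a holomorphic vector bundle with a real-analytic Hermitian metric. Suppose that $E$ has rank at least $2$, or that it is a line bundle with negative curvature. If the unit sphere bundle has a relation at one point, then $h$ is algebraic.
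\end{Thm}

The next result lets us treat K\"ahler classes that are not assumed to come from line bundles.

\begin{Pro}\label{periods}
Let $\omega$ be a real-analytic K\"ahler form on a simply connected compact manifold $X$, and let $\phi$ be a local potential. If the hypersurface $\Im w=\phi(z,\bar z)$ has a relation at one point, then a positive multiple of $[\omega]$ is integral.
\end{Pro}

\begin{Thm}\label{flat}
Let $X$ be a compact manifold with trivial canonical bundle. Then every algebraic Ricci-flat K\"ahler metric on $X$ is flat.
\end{Thm}

\begin{proof}[Proof of Theorem~\ref{cy}]
The metric is real-analytic by elliptic regularity for the Monge--Amp\`ere equation. We shall show that the hypersurfaces (a) and (b) have no relation at any point.

The universal cover of $X$ is a K\"ahler product $\C^m\times X_0$, where $\C^m$ is flat and $X_0$ is compact, simply connected and has trivial canonical bundle \cite{Be}. The factor $X_0$ is not flat, and in particular $\dim X_0\ge2$. A relation for (a) restricts, for a generic fixed $(y,u)\in T\C^m$ with $|u|<1$, to a relation for the hypersurface $|v|^2=1-|u|^2$ in $TX_0$. The latter is a dilate of the unit tangent bundle. In (b), a change of potential amounts to a biholomorphic change of $w$. So we can take $\phi=|y|^2+\phi_0$ and restrict to a generic fixed $y\in\C^m$. In both cases we may therefore assume $X=X_0$.

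If (a) has a relation, then $g$ is algebraic by Theorem~\ref{chow}. This contradicts Theorem~\ref{flat}.

Suppose that (b) has a relation. By Proposition~\ref{periods} and Kodaira's theorem, $X$ is projective. Moreover, for some $\lambda>0$ there is a Hermitian line bundle $(E,h)$ whose metric equals $e^{\lambda\phi}$ in suitable local frames. The substitution $v=e^{i\lambda w/2}$ identifies (b) locally with the circle bundle $|v|^2e^{\lambda\phi}=1$. By Theorem~\ref{chow}, $h$ is algebraic. Hence so is $g_{i\bar j}=\lambda^{-1}\d_i\bar\d_j\log h$, and we reach the same contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{transc} and \ref{bundles}]
Let $K$ be the field generated by the holomorphic functions on $U$ and their conjugates. Suppose that the coefficients $h_{i\bar j}$ of a Hermitian metric in a holomorphic frame over $U$ generate a finite extension $K'$ of $K$. Consider the polynomial
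$$\rho:=1-\sum h_{i\bar j}v_i\bar v_j\in K'[v,\bar v].$$
Its norm belongs to $K[v,\bar v]$, is divisible by $\rho$ and has constant term $1$. After clearing denominators it becomes a relation of the sphere bundle. For $h=g$ this was excluded in the preceding proof, which gives Theorem~\ref{transc}. Together with Corollary~\ref{dense}, the same construction gives the ``if'' part of Theorem~\ref{bundles}. The ``only if'' part follows from Lemma~\ref{dictionary} and Theorem~\ref{chow}.
\end{proof}

\begin{Rem}
Simple connectivity cannot be omitted from Theorem~\ref{bundles}. A line bundle with translation invariant negative curvature over an abelian variety has a locally spherical circle bundle, but its metric is not algebraic, by Theorem~\ref{liouville} below. We also stress that Theorem~\ref{transc} concerns holomorphic charts and maps. It makes no assertion about arbitrary real coordinates.
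\end{Rem}

\section{Continuation of shortest relations}\label{continuation}

\subsection{A reflection identity}
We pass from one Segre variety to the next, as in the method of Segre sets of Baouendi--Ebenfelt--Rothschild \cite{BER96,BER99} and in \cite{MZ}. In those works the passage relies on nondegeneracy of the map or on positivity of the target. Here it comes from the minimality of $r$.

\begin{Lem}\label{reflect}
Let \eqref{relation} be a shortest relation at $x$. Let $\xi=(\xi_1,\dots,\xi_d)$ be the coordinate vector fields along the fibers, in a chart where $\cM\to\cX$ is a coordinate projection. Then:
\begin{enumerate}
\item[(i)] $f_0,\dots,f_r$ are linearly independent over $\C$, and so are $k_0,\dots,k_r$;
\item[(ii)] each $f_j$ is a rational expression in the derivatives $\xi^\alpha k_i$;
\item[(iii)] $dP$ does not vanish identically on $\cM$.
\end{enumerate}
The statement symmetric to {\rm(ii)} holds for the $k_j$.
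\end{Lem}

\begin{proof}
If (i) failed, $P$ could be rewritten with fewer terms. Note also that $r\ge1$.

Let $F$ be the field of meromorphic germs at $x$ that come from $\cX$. It consists exactly of the germs annihilated by all $\xi_i$. The germs $k_1,\dots,k_r$ are linearly independent over $F$, since by (i) a dependence would be a relation with fewer terms. By the Wronskian criterion \cite[Ch.~II, \S1]{Ko}, there are multiindices $\alpha_1,\dots,\alpha_r$ with $\det(\xi^{\alpha_i}k_j)_{1\le i,j\le r}\not\equiv0$. Applying the operators $\xi^{\alpha_i}$ to \eqref{relation} and using Cramer's rule, we obtain (ii).

If $dP$ vanished on $\cM$, then $\sum_{j\ge1}(\d f_j/\d Z_i)\,k_j=0$ on $\cM$ for every $i$. The independence over $F$ would make all $f_j$ constant, contrary to (i).
\end{proof}

\subsection{Continuation along paths}

\begin{proof}[Proof of Theorem~\ref{continue}]
We show that every $x_0\in\cM$ has a connected neighborhood $B'$ with the following property: the functions of any shortest relation at any point $x_1\in B'$ extend meromorphically to $B'$. This suffices, because a path is covered by finitely many such neighborhoods, and because \eqref{relation}, constancy along the fibers and linear independence over $\C$ persist under continuation.

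We first choose $B'$. Let $B$ be a connected neighborhood of $x_0$ on which each of the two projections is a coordinate projection in some chart. Consider the coordinate vector fields along the fibers of both projections. Among them we can choose $V_1,\dots,V_m$, where $m=\dim\cM$ and repetitions are allowed, such that for
$$\Phi_t:=\exp(t_mV_m)\circ\dots\circ\exp(t_1V_1)$$
the map $t\mapsto\Phi_t(x_0)$ has generic rank $m$. Indeed, suppose that the first $l<m$ fields give generic rank $l$. The image then contains a submanifold of dimension $l$. By finite type, one of our fields is not tangent to it, and we take that field as $V_{l+1}$.

Choose a ball $B_1$ around $x_0$ and a polydisc $T$ around $0\in\C^m$ such that
$$\Psi(x,t,s):=\Phi_s^{-1}(\Phi_t(x))$$
and all its intermediate compositions map $B_1\times T\times T$ into $B$. Fix $t^*\in T$ at which $t\mapsto\Phi_t(x_0)$ has rank $m$. We have $\Psi(x,t,t)=x$. By the implicit function theorem, there are a ball $B'\subset B_1$ around $x_0$ and a holomorphic map $\sigma\colon B'\times B'\to T$ with
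\begin{equation}\label{section}
\Psi(x,\sigma(x,y),t^*)=y,\qquad\sigma(x,x)=t^*.
\end{equation}

Now take a shortest relation at $x_1\in B'$. Let $L$ be the field of germs at $x_1$ generated by the meromorphic functions on $B$ and all derivatives $\d_Z^\alpha f_j$. Define $L'$ in the same way using the $\d_\zeta^\alpha k_j$. By the chain rule, both fields are stable under all holomorphic vector fields on $B$. Lemma~\ref{reflect} gives $f_j\in L'$. Since each $\d/\d Z_i$ lifts to $B$, it follows that $L\subset L'$, and by symmetry $L=L'$. Consequently, \emph{for each $i$, the field $L$ is generated by meromorphic functions on $B$ and by elements annihilated by $V_i$.}

We claim that, for $u\in L$, the germ of $u\circ\Psi$ at $(x_1,0,0)$ is a rational expression in meromorphic functions on $B_1\times T\times T$ and in elements of $L$ evaluated at $x$. Let $\Psi_l$ be the composition of the first $l$ flows in $\Psi$. Each $\Psi_l$ is a submersion, so composition with it is a homomorphism of fields. The claim is trivial for $\Psi_0$. Suppose that it holds for $\Psi_{l-1}$ and that the next flow is that of $V_i$. If $u$ is meromorphic on $B$, then $u\circ\Psi_l$ is meromorphic on $B_1\times T\times T$. If $V_iu=0$, then $u\circ\Psi_l=u\circ\Psi_{l-1}$. These two kinds of elements generate $L$, so the claim holds for $\Psi_l$.

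Thus $u\circ\Psi$ extends to a meromorphic function $\tilde u$ on $O\times T\times T$, where $O\subset B'$ is a small ball around $x_1$. The map $\Psi$ sends the connected set $\{(x_1,t,t):t\in T\}$ to $x_1$. By the identity theorem, $\tilde u=u\circ\Psi$ near every point of this set, in particular near $(x_1,t^*,t^*)$. In view of \eqref{section}, the function $\tilde u(x,\sigma(x,y),t^*)$ is therefore well defined and meromorphic on $O\times B'$, and it equals $u(y)$ near $(x_1,x_1)$. It is then independent of $x$ and extends $u$ to $B'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dense}]
Choose a connected complexification $\cM$ of $M$ that is of finite type. By Theorem~\ref{continue}, there is a shortest relation at every point of $M$. After clearing denominators we can write it as $P=A\rho$, and $A|_{\cM}\not\equiv0$ by Lemma~\ref{reflect}(iii). Since $M$ is maximally totally real in $\cM$, the function $A(Z,\bar Z)$ vanishes only on a nowhere dense subset of $M$. Lemma~\ref{dictionary} applies at all other points.
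\end{proof}

\subsection{Two examples}
The first example shows that the dense open subset in Theorem~\ref{propag} cannot be replaced with all of $M$.

\begin{Exa}\label{exceptional}
Let $M\subset\C^2$ be given for small $|z|$ by $\Im w=\phi(z,\bar z)$, where
$$\phi(z,\chi):=\frac{e^z-e^\chi}{z-\chi}=\sum_{a,b\ge0}\frac{z^a\chi^b}{(a+b+1)!}.$$
It is strongly pseudoconvex, and its complexification is $w=Q(z,\chi,\tau):=\tau+2i\phi(z,\chi)$. The relation $(z-\chi)(w-\tau)-2i(e^z-e^\chi)=0$ shows that $M$ is embeddable wherever $\Im z\ne0$.

Suppose that $M$ is embeddable at $p=(0,i)$, and take $P$ as in Lemma~\ref{dictionary}. Then $P_w(p,\bar p)\ne0$. Let $\zeta(\chi):=(\chi,i-2i\phi(0,\chi))$, so that $Q(0,\zeta(\chi))=i$. By implicit differentiation, as in \cite[\S3.3]{Za}, every $Q_{z^l}(0,\zeta(\chi))$ with $l\ge1$ is a polynomial in the functions $k_j(\zeta(\chi))$ and $1/P_w(p,\zeta(\chi))$. Up to constant factors, these derivatives are
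$$R_l(\chi):=\chi^{-l-1}\Big(e^\chi-\sum_{b\le l}\frac{\chi^b}{b!}\Big).$$
Hence $\chi$, $e^\chi$ and all $R_l$ lie in one finitely generated subalgebra $A\subset\C\{\chi\}$. Since $\chi$ and $e^\chi$ are algebraically independent, the fraction field of $A$ has a $\C$-derivation $D$ with $D\chi=0$ and $De^\chi=1$. By finite generation, $aD(A)\subset A$ for some nonzero $a\in A$. Then $aDR_l=a\chi^{-l-1}$ is holomorphic for every $l$, a contradiction.
\end{Exa}

\begin{Exa}\label{hjy}
The hypersurface $\Im w=e^{|z|^2}-1$ of \cite{HJY} is not embeddable at any point. After a translation, its complexification is $\cM=\{w-\tau=2ie^{z\chi}\}\cong\C^3$, which is of finite type. Suppose that it has a relation. By Theorem~\ref{continue}, it has a shortest one with $f_j(z,w)$ and $k_j(\chi,\tau)$ meromorphic on $\C^2$.

By Lemma~\ref{reflect}(ii), all derivatives of the $f_j$ are, on $\cM$, rational in $z,\chi,e^{z\chi}$ and the derivatives of the $k_j$, and vice versa. Apply this along the chain
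$$(a,c),\qquad(\chi,c-2ie^{a\chi}),\qquad(b,H(\chi)),$$
where $H(\chi):=c+2i(e^{b\chi}-e^{a\chi})$. For generic fixed $a,b,c$ we obtain $f_j(b,H(\chi))\in\C(\chi,e^{a\chi},e^{b\chi})$. The Nevanlinna characteristic of this function is thus $O(T(r,H))$. By Clunie's theorem \cite{Cl}, $T(r,f\circ H)/T(r,H)\to\infty$ for every transcendental meromorphic $f$. Hence $f_j(b,\cdot)$ is rational for generic $b$. Some bound on its degree holds for uncountably many $b$, and the Wronskian criterion then shows that $f_j\in K(w)$, for a finitely generated field $K$ of meromorphic functions of $z$.

For generic fixed $(\chi,\tau)$, the sum $\sum k_j(\chi,\tau)f_j(z,w)$ is a nonzero element of $K(w)$ vanishing at $w=\tau+2ie^{\chi z}$. So $e^{\chi z}$ is algebraic over $K$ for uncountably many $\chi$. This is impossible, since these functions are algebraically independent for rationally independent values of $\chi$.
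\end{Exa}

\section{Applications to sphere bundles}\label{applications}

\subsection{Algebraicity of the metric}

\begin{proof}[Proof of Theorem~\ref{chow}]
Write $E^\times$ for the complement of the zero section. We may assume that it is simply connected. This is automatic when the rank is at least $2$. If $E$ is a negative line bundle, then $X$ is projective and $E=E_0^m$ with $m\ge1$ and $c_1(E_0)$ primitive. We can replace $(E,h)$ with $(E_0,h^{1/m})$, since the two circle bundles are locally equivalent. As $\pi_2(X)=H_2(X,\Z)$, the homotopy sequence shows that $E_0^\times$ is simply connected.

For small $\eps$, set
$$\cM:=\{(v,v')\in E_z\times\overline E_\chi:\ (z,\chi)\in N_\eps,\ h(v,v')=1\}.$$
Both $\cM\to E^\times$ and $\cM\to\overline E{}^\times$ are fiber bundles with contractible fibers. In particular $\cM$ is simply connected. The Levi form of $\cM$ is nowhere zero. For line bundles it is the complexified curvature, and in higher rank it is already nonzero on the quadrics $h(v,v')=1$ with $(z,\chi)$ fixed. Thus $\cM$ is of finite type. By Theorem~\ref{continue}, it has a shortest relation with $f_j$ meromorphic on $E^\times$ and $k_j$ meromorphic on $\overline E{}^\times$.

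These functions extend meromorphically across the zero sections. Indeed, by Levi's theorem \cite[Ch.~9, \S5]{GR}, meromorphic functions on a normal complex space extend across analytic sets of codimension at least $2$. If the rank is at least $2$, this applies directly. If $E$ is a negative line bundle, it applies after contracting the zero section to a normal point \cite{Gr}.

We next extend $f_j$ to $\widehat E:=\P(E\oplus\cO)$ by reflection along complex lines. Identify $E^\times$ with the complement of the zero section in the tautological line bundle over $\P(E)$. Choose local coordinates $b$ on $\P(E)$ and a fiber coordinate $w$, and let $(b',\tau)$ be the conjugate coordinates. For $(b,b')$ in a small polydisc around a point of the diagonal, $\cM$ is given by
$$w\,\tau\,h(b,b')=1,\qquad w\in\C\setminus\{0\},$$
where $h(b,b')$ is holomorphic and has no zeros. By Lemma~\ref{reflect}(ii), $f_j(b,w)$ is a rational expression in the derivatives with respect to $b'$ of the functions
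$$k_i\Big(b',\frac1{w\,h(b,b')}\Big).$$
These are meromorphic at $w=\infty$, because the $k_i$ are meromorphic at $\tau=0$. Hence $f_j$ is meromorphic on $\widehat E$. In the same way $k_j$ is meromorphic on the conjugate manifold.

So $P=\sum f_jk_j$ is a nonzero meromorphic function on $\widehat E\times\overline{\widehat E}$, and its zero divisor contains $\cM$. Over a small polydisc in $X\times Y$, this divisor is defined by a bihomogeneous polynomial $\Pi_{z,\chi}(v,v_0;v',v_0')$ with coefficients holomorphic in $(z,\chi)$. Let $\mathcal Z$ be the set of all points $(z,\chi,[\gamma:\gamma_0])$ of $\P\big((E^*\boxtimes\overline E{}^*)\oplus\cO\big)$ such that
$$\gamma(v,v')-\gamma_0v_0v_0'\quad\text{divides}\quad\Pi_{z,\chi}.$$
Divisibility is a Zariski closed condition, so $\mathcal Z$ is a compact analytic set. Its fiber over $(z,\chi)$ is finite whenever $\Pi_{z,\chi}\not\equiv0$, hence generically. For $(z,\chi)\in N_\eps$, the polynomial $\Pi_{z,\chi}$ vanishes on the irreducible quadric $h(v,v')=v_0v_0'$. Thus $\mathcal Z$ contains the graph of $h$. An irreducible component containing the graph dominates $X\times Y$ and therefore has dimension $2n$.
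\end{proof}

\subsection{Periods of the K\"ahler class}

\begin{proof}[Proof of Proposition~\ref{periods}]
Choose a finite cover of $X$ by small open sets $U_a$ such that these sets and all their nonempty intersections are contractible. Choose potentials $\phi_a$ whose complexifications are defined on $U_a\times\overline U_a$ and have nondegenerate mixed Hessian there. Here $\overline U_a$ denotes the conjugate manifold. Write $\phi_a-\phi_b=\Im u_{ab}$ with $u_{ab}=-u_{ba}$ holomorphic. The real constants
$$\kappa_{abc}:=u_{ab}+u_{bc}+u_{ca}$$
form a \v Cech cocycle representing a nonzero real multiple of $[\omega]$.

The correspondence $\cM_a:=\{w-\tau=2i\phi_a(z,\chi)\}\cong U_a\times\overline U_a\times\C$ is contractible and of finite type. By Theorem~\ref{continue}, its shortest relations are globally defined. Denote their set by $S_a$. The group $\C$ acts on $S_a$ by simultaneous translation of $w$ and $\tau$. The substitution $(w,\tau)\mapsto(w+u_{ab}(z),\tau+\bar u_{ab}(\chi))$ identifies an open part of $\cM_b$ with one of $\cM_a$. Again by Theorem~\ref{continue}, it induces an equivariant bijection $T_{ab}\colon S_b\to S_a$. In particular, all $S_a$ are nonempty. The composition $T_{ab}T_{bc}T_{ca}$ is the translation by $\kappa_{abc}$.

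The orbit sets $S_a/\C$ therefore form a locally constant sheaf on $X$, which is constant since $X$ is simply connected. So we can choose $s_a\in S_a$ such that $T_{ab}s_b$ is the translate of $s_a$ by some $\mu_{ab}\in\C$. All $s_a$ have the same stabilizer $\Gamma\subset\C$, and
$$\kappa_{abc}-(\mu_{ab}+\mu_{bc}+\mu_{ca})\in\Gamma.$$
Hence the periods of $[\kappa]$ over $H_2(X,\Z)$ lie in $\Gamma\cap\R$.

Some function $f_j(z,w)$ of the relation $s_a$ depends on $w$. Otherwise $P$ would vanish identically, since $(z,\chi,\tau)$ are coordinates on $\cM_a$. It follows that $\Gamma$ is discrete. Thus $\Gamma\cap\R$ is cyclic, which proves the proposition.
\end{proof}

\section{Algebraic Ricci-flat metrics}\label{ricci}

\subsection{Primitives and factors of holomorphic volume forms}
The two lemmas in this subsection express familiar properties of the $(n,0)$ part of the cohomology of a Zariski open set. We give direct proofs.

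Let $V$ be a compact complex manifold of dimension $n$ and $D\subset V$ a divisor with simple normal crossings. Denote by $\cA$ the algebra of smooth forms on $V\setminus D$ that, in local charts with $D=\{z_1\cdots z_l=0\}$, are finite sums of forms
\begin{equation}\label{moderate}
\prod_{i\le l}z_i^{-a_i}(\log|z_i|^2)^{b_i}\,\psi,\qquad a_i,b_i\in\N=\{0,1,\dots\},
\end{equation}
with $\psi$ smooth across $D$. This algebra is stable under $\d$.

\begin{Lem}\label{stokes}
Let $\Theta$ be a holomorphic $n$-form on $V$. If $\Theta=\d\eta$ on $V\setminus D$ for some $\eta\in\cA$ of type $(n-1,0)$, then $\Theta=0$.
\end{Lem}

\begin{proof}
Let $\rho$ be the squared norm of the canonical section of $\cO(D)$ in a smooth metric. For large $\Re s$, Stokes' theorem gives
\begin{equation}\label{zeta}
\int_V\rho^s\,\Theta\wedge\overline\Theta=-s\int_V\rho^s\,\d\log\rho\wedge\eta\wedge\overline\Theta.
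\end{equation}
By a partition of unity, the last integral is a finite sum of integrals of $|z_1\cdots z_l|^{2s}$ times forms \eqref{moderate}, where $\psi$ has compact support and is entire in $s$. Integrate first over the arguments of $z_1,\dots,z_l$. This selects the Fourier coefficient of index $(a_1,\dots,a_l)$ of the density of $\psi$, which is $O(\prod|z_i|^{a_i})$ by Taylor's formula. The remaining integral converges and is holomorphic for $\Re s>-1$. Continuing \eqref{zeta} to $s=0$, we obtain $\int\Theta\wedge\overline\Theta=0$.
\end{proof}

\begin{Lem}\label{factors}
Let $\Theta$ be a holomorphic $n$-form on a compact K\"ahler manifold $V$ of dimension $n$. If $\Theta=\alpha_1\wedge\dots\wedge\alpha_n$ with closed meromorphic $1$-forms $\alpha_j$, then $\Theta=\beta_1\wedge\dots\wedge\beta_n$ with holomorphic $1$-forms $\beta_j$.
\end{Lem}

\begin{proof}
Blowing up does not change the spaces of holomorphic forms, so we may assume that the poles lie on a divisor $D$ as above. In a polydisc chart, a closed meromorphic form with poles on $D$ can be written as
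$$\alpha=du+\sum c_i\frac{dz_i}{z_i}=\d\Big(u+\sum c_i\log|z_i|^2\Big),$$
where $u$ is meromorphic and the residue $c_i\in\C$ depends only on the component of $D$. The difference of two such local primitives is the sum of a meromorphic function and a smooth one, and it is annihilated by $\d$. The meromorphic summand then has locally bounded differential, so the difference is smooth.

A partition of unity now gives a function $v\in\cA$ such that $\alpha-\d v$ is a smooth $\d$-closed $(1,0)$-form on $V$. By Hodge theory, this form is the sum of a closed holomorphic form and $\d$ of a smooth function. Thus $\alpha_j=\beta_j+\d v_j$, with $\beta_j$ closed and holomorphic and $v_j\in\cA$. It follows that $\Theta-\beta_1\wedge\dots\wedge\beta_n\in\d\cA$, and Lemma~\ref{stokes} applies.
\end{proof}

\subsection{Parallel factors}\label{parallel}
We begin the proof of Theorem~\ref{flat}, where we may assume $n\ge2$. Let $\Omega$ be a nowhere vanishing holomorphic $n$-form on $X$, and write $\Omega_Y$ for its conjugate regarded as a holomorphic form on $Y$. Since $g$ is Ricci-flat and $X$ is compact, $\Omega$ has constant norm. We normalize it so that $\det(g_{i\bar j})=1$ in coordinates where $\Omega=dz_1\wedge\dots\wedge dz_n$. In such coordinates put
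$$\alpha_i:=\sum_jg_{i\bar j}(z,\chi)\,d\chi_j.$$
The K\"ahler condition and the Monge--Amp\`ere equation complexify to
\begin{equation}\label{MA}
d_\chi\alpha_i=0,\qquad\alpha_1\wedge\dots\wedge\alpha_n=\Omega_Y\qquad\text{on }N_\eps.
\end{equation}

Let $W$ be a resolution, by blow-ups, of the irreducible $2n$-dimensional analytic set containing the graph of $g$. Since that set lies in a projective bundle over $X\times Y$, the manifold $W$ is compact K\"ahler. It has projections $p\colon W\to X$ and $q\colon W\to Y$ such that $(p,q)$ is surjective and generically finite. The graph gives a \emph{meromorphic section}
\begin{equation}\label{sheet}
\sigma\colon N_\eps\dashrightarrow W
\end{equation}
of $(p,q)$. The tautological tensor $\gamma/\gamma_0$ is meromorphic on $W$ and pulls back to $g$ under $\sigma$. By the identity theorem, it satisfies \eqref{MA} on all of $W$.

Let $X^\circ$ be the set of regular values of $p$. Its complement is a proper analytic subset of $X$. The fibers $W_z$, $z\in X^\circ$, form a smooth family of compact K\"ahler manifolds of dimension $n$, which we allow to be disconnected. Fix a generic $z_0\in X^\circ$. Then each component of $W_{z_0}$ dominates $Y$ and is not contained in the polar set of $\gamma/\gamma_0$. Degrees are locally constant in a smooth family, so each component of each $W_z$ dominates $Y$. By \eqref{MA} and Lemma~\ref{factors},
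\begin{equation}\label{beta}
q^*\Omega_Y=\beta_1\wedge\dots\wedge\beta_n\qquad\text{on }W_{z_0},
\end{equation}
with holomorphic $1$-forms $\beta_j$.

Parallel transport in cohomology need not keep the classes $\beta_j$ holomorphic. We shall replace them with their components in the unitary flat part of the Hodge bundle (cf.\ Fujita \cite{Fu}). Put $H^l:=H^l(W_{z_0},\C)$. For a point $\hat z$ of the universal cover of $X^\circ$, transport the Hodge decomposition of the corresponding fiber to $H^l$, and denote its summands by $H^{a,b}(\hat z)$. Let $\omega_Y$ be a K\"ahler form on $Y$. The Hermitian form
$$\langle a,b\rangle:=i\int_{W_z}a\wedge\bar b\wedge q^*\omega_Y^{n-1}$$
on the first cohomology is preserved by parallel transport. It is positive definite on $H^{1,0}(\hat z)$ and negative definite on $H^{0,1}(\hat z)$, and these two spaces are orthogonal. Define
$$\cU:=\bigcap_{\hat z}H^{1,0}(\hat z),\qquad\text{so that}\qquad\cU^\perp=\sum_{\hat z}H^{0,1}(\hat z).$$
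The form is positive definite on $\cU$. Hence $H^1=\cU\oplus\cU^\perp$, and $\pi_1(X^\circ,z_0)$ acts on $\cU$ by unitary transformations. Let $G$ be the closure of its image, a compact group.

\begin{Lem}\label{unitary}
There are $e_1,\dots,e_n\in\cU$ such that
$$(ke_1)\wedge\dots\wedge(ke_n)=q^*\Omega_Y\qquad\text{for all }k\in G.$$
The same identity of holomorphic forms holds on every $W_z$, after parallel transport along any path in $X^\circ$.
\end{Lem}

\begin{proof}
Let $e_j$ be the component of $\beta_j$ in $\cU$, and set
$$\nu:=[q^*\Omega_Y]-e_1\wedge\dots\wedge e_n\in H^n.$$
The class $[q^*\Omega_Y]$ comes from $W$ and is therefore parallel. Thus $\nu\in H^{n,0}(\hat z)$ for every $\hat z$. For reasons of type, the product of $\bar\nu$ with $H^{0,1}(\hat z)$ vanishes for every $\hat z$. Hence so does its product with $\cU^\perp$. By \eqref{beta}, $\nu$ is a sum of products each having a factor in $\cU^\perp$. It follows that $\nu\wedge\bar\nu=0$, and so $\nu=0$.

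Cup products are preserved by parallel transport, and holomorphic forms are determined by their classes. This gives the assertion for $k$ in the monodromy group, and by continuity for all $k\in G$.
\end{proof}

\subsection{Bounded frames and the second Chern form}
So far the section \eqref{sheet} has only been used on a small open set. We now use its existence along the whole diagonal.

Transport $e\in\cU$ to a simply connected open set $O\subset X^\circ$ along some path. The result is a holomorphic family of holomorphic $1$-forms on the fibers $W_z$, that is, a section of $\Omega^1_{W/X}$ over $p^{-1}(O)$ (see \cite[Ch.~10]{Vo}). Its pullback
$$\sigma^*e=\sum_je^j(z,\chi)\,d\chi_j$$
is holomorphic on $N_\eps\cap(O\times Y)$, because the indeterminacy set of $\sigma$ has codimension at least $2$. For generic $z$, the map $\sigma(z,\cdot)$ embeds a dense open part of the ball $\{\chi:\dist(z,\bar\chi)<\eps\}$ into $W_z$ as a section of $q$. Therefore
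$$i\int_{\dist(z,\bar\chi)<\eps}\sigma^*e\wedge\overline{\sigma^*e}\wedge\omega_Y^{n-1}\le\langle e,e\rangle.$$
By the mean value inequality and continuity,
\begin{equation}\label{bound}
|\sigma^*e|^2\le C\langle e,e\rangle\qquad\text{on }N_{\eps/2}\cap(O\times Y),
\end{equation}
where $C$ does not depend on $e$, on $O$ or on the path.

To control the derivatives we use a metric of Poincar\'e type, as in Mumford \cite{Mu}. Choose a modification $\widetilde X\to X$ that is an isomorphism over $X^\circ$, with $\widetilde X$ smooth and $\widetilde X\setminus X^\circ$ a divisor with simple normal crossings. Cover $\widetilde X$ by finitely many polydiscs, each relatively compact in a larger one that meets $X^\circ$ in $(\Delta^*)^l\times\Delta^{n-l}$. Take the larger ones so small that their images in $X$ have diameter less than $\eps/8$. Gluing the product Poincar\'e metrics of these charts, we obtain a complete Riemannian metric $g_P$ on $X^\circ$. It has finite volume and dominates a constant multiple of $g$.

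Consider the restriction to the diagonal,
$$A_e(z):=(\sigma^*e)(z,\bar z)\in\overline{T^*_zX}.$$
For fixed $\chi$ near the conjugate of the image of a chart, the functions $e^j(\cdot,\chi)$ are holomorphic on the universal cover of $(\Delta^*)^l\times\Delta^{n-l}$ and bounded there by \eqref{bound}. By the Schwarz--Pick lemma, their differentials are bounded in the Poincar\'e metric. Their derivatives in $\chi$ are bounded by the Cauchy estimates. If $\nabla$ denotes the Levi-Civita connection of $g$ on $\overline{T^*X}$, we conclude that
\begin{equation}\label{bound1}
|A_e|^2+|\nabla A_e|_{g_P}^2\le C'\langle e,e\rangle,
\end{equation}
where the bundle $\overline{T^*X}$ carries the metric induced by $g$.

\begin{proof}[End of the proof of Theorem~\ref{flat}]
Let $k\in G$. By Lemma~\ref{unitary},
$$A_{ke_1}\wedge\dots\wedge A_{ke_n}=\overline\Omega\qquad\text{on }O.$$
So the $A_{ke_j}$ form a frame of $\overline{T^*X}$ over $O$. It is bounded by \eqref{bound1} and its determinant has constant norm, hence the dual frame is bounded as well. Let $a_k$ and $R_k=da_k+a_k\wedge a_k$ be the connection and curvature matrices of $\nabla$ in this frame. Both are bounded with respect to $g_P$, uniformly in $k$, $O$ and the path. The same is then true of the Chern--Simons form
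$$\vartheta_k:=\tr\Big(a_k\wedge R_k-\frac13\,a_k\wedge a_k\wedge a_k\Big).$$
It satisfies $d\vartheta_k=\tr(R\wedge R)$, where $R$ is the curvature of $\nabla$.

A different choice of path replaces $k$ with $k_0k$ for a fixed $k_0\in G$. The average with respect to the normalized Haar measure,
$$\vartheta:=\int_G\vartheta_k\,dk,$$
is therefore a globally defined smooth form on $X^\circ$. It is bounded with respect to $g_P$, and $d\vartheta=\tr(R\wedge R)$.

Let $\omega$ be the K\"ahler form of $g$. The form $\vartheta\wedge\omega^{n-2}$ and its differential are integrable on the complete manifold $(X^\circ,g_P)$. By Gaffney's version of Stokes' theorem \cite{Ga}, the integral of the differential vanishes:
$$\int_X\tr(R\wedge R)\wedge\omega^{n-2}=0.$$
Since $g$ is Ricci-flat, $R$ is a primitive $(1,1)$-form with values in the skew-Hermitian endomorphisms. The integrand thus equals $c_n|R|^2\omega^n$ with a constant $c_n\ne0$. Hence $R=0$.
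\end{proof}

\appendix

\section{Obstructions to elementary formulas}\label{elementary}

Theorem~\ref{transc} allows arbitrary holomorphic functions, combined by algebraic operations. Here we start from rational functions only, but allow exponentials and logarithms in any combination. Following Liouville (see \cite{Ro}), an extension $F_0\subset F_m$ of fields of meromorphic functions on a domain is called \emph{elementary} if it is obtained by finitely many steps $F_{l+1}=F_l(\theta)$ of the following kinds: $\theta$ is algebraic over $F_l$, or $d\theta=\theta\,du$, or $d\theta=du/u$, with $u\in F_l$.

\begin{Thm}\label{liouville}
Let $\phi$ be a local potential of a Ricci-flat K\"ahler metric on a projective manifold $X$. Then $\phi(z,\chi)$ does not belong, on any open set, to an elementary extension of $\C(X\times\overline X)$.
\end{Thm}

For an elliptic curve this reduces to Liouville's theorem that integrals of the first kind are not elementary. We need a form of that theorem in several variables.

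Let $F$ be a field of characteristic zero with commuting derivations $\d_1,\dots,\d_n$. They extend uniquely to the algebraic closure $F^{\rm a}$. Let $\Lambda(F)$ be the polynomial ring over $F^{\rm a}$ in independent symbols $\ell_a$, $a\in F^{\rm a}\setminus\{0\}$, with $\d_i\ell_a:=\d_ia/a$.

\begin{Lem}\label{retract}
Let $F\subset F(\theta)$ be a step of one of the three kinds above. Then there is an $F$-linear map $T\colon\Lambda(F(\theta))\to\Lambda(F)$ that commutes with all $\d_i$ and satisfies $T(1)=1$.
\end{Lem}

\begin{proof}
If $\theta$ is algebraic, the two rings are isomorphic. Suppose that it is transcendental. Embed $F(\theta)^{\rm a}$ into the field of Puiseux series in $1/\theta$ over $F^{\rm a}$. The derivations act on such series term by term. The embedding respects them, by uniqueness of their extension to the algebraic closure.

Let $S$ be the ring of Puiseux series in $1/\theta$ with coefficients in $\Lambda(F)$. In the exponential case put $L:=u\in S$. In the logarithmic case let $L$ be a new variable with $\d_iL:=\d_i\theta/\theta$. A nonzero $b\in F(\theta)^{\rm a}$ has the form $b=a\theta^q(1+\delta)$, where $a\in F^{\rm a}$, $q\in\mathbb Q$ and $\delta$ contains only negative powers of $\theta$. The assignment
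$$\ell_b\mapsto\ell_a+qL+\sum_{j\ge1}(-1)^{j-1}\delta^j/j$$
defines a homomorphism of differential rings $\Lambda(F(\theta))\to S[L]$. It remains to define $T$ on $S[L]$.

In the exponential case we have $\d_i(a\theta^q)=(\d_ia+qa\,\d_iu)\theta^q$, so we can let $T$ take the coefficient of $\theta^0$.

In the logarithmic case, define constants $c_{q,j}$ by
$$\sum_{j\ge0}c_{q,j}\frac{s^j}{j!}=\binom{q+s}{q}\quad\text{for }q\in\N,\qquad c_{q,j}=0\quad\text{for }q\notin\N.$$
Set $T(a\theta^qL^j):=c_{q,j}\,a\,\ell_u^{\,q}$ for $a\in\Lambda(F)$. Only finitely many terms of a series have a nonzero image. We have
$$\d_i(\theta^qL^j)=\frac{\d_iu}{u}\,\theta^{q-1}(qL^j+jL^{j-1}).$$
Hence $T$ commutes with $\d_i$ provided that $qc_{q-1,j}+jc_{q-1,j-1}=qc_{q,j}$. For a positive integer $q$ this follows from $(q+s)\binom{q-1+s}{q-1}=q\binom{q+s}{q}$. For all other $q$ both sides vanish.
\end{proof}

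\begin{proof}[Proof of Theorem~\ref{liouville}]
After passing to a finite unramified cover, we may assume that $X$ has a nowhere vanishing holomorphic $n$-form $\Omega$ \cite{Be}. Use rational functions $z_1,\dots,z_n$ as coordinates near a generic point, and put $\d_i:=\d/\d z_i$.

Suppose that $\phi$ lies in an elementary extension. Such an extension is stable under differentiation, so it contains the $\phi_{\chi_j}$. It is described by finitely many functions and identities, all of which can be restricted to a generic slice $\chi={\rm const}$. The functions $Z_j:=\phi_{\chi_j}(\cdot,\chi)$ therefore lie in an elementary extension $F_m$ of $F_0=\C(X)$. The complexified Monge--Amp\`ere equation gives
$$\Omega=c\,dZ_1\wedge\dots\wedge dZ_n=d(c\,Z_1\,dZ_2\wedge\dots\wedge dZ_n)$$
with a constant $c$. Applying the maps of Lemma~\ref{retract} successively to the coefficients, we obtain $\Omega=d\eta$, where $\eta$ is an $(n-1)$-form with coefficients in $\Lambda(F_0)$.

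The finitely many algebraic functions occurring in $\eta$ are rational on a projective manifold $V$ with a surjective generically finite morphism to $X$. We can choose $V$ such that their zeros and poles, and the poles of the $z_i$, lie on a divisor with simple normal crossings. Replace each symbol $\ell_a$ with the function $\log|a|^2$. Since $\d\log|a|^2=da/a$, the pullback of $\Omega$ to $V$ belongs to $\d\cA$. This contradicts Lemma~\ref{stokes}.
\end{proof}

\end{document}
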